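# Nil algebras of prescribed growth, and simple nil algebras over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, over every field, a finitely generated infinite-dimensional nil algebra of Gelfand–Kirillov dimension two. Over countable fields we prove the conjecture of Alahmadi, Alsulami, Jain and Zelmanov that every superlinear growth function of an algebra is equivalent to the growth function of a nil algebra. In particular, nil algebras of quadratic growth exist. Over uncountable fields we prove the conjecture for every growth class except $n^2$. We also show that a simple nil algebra exists over every field.

## 1. Introduction

Algebras are associative, over a field $K$, and need not be unital. If $A$ is generated by a finite-dimensional space $V$, its growth function is $n\mapsto\dim(K+V+\dots+V^n)$. As in [KL, GZ], we write $f\preceq g$ if $f(n)\le Cg(Cn)$ for some constant $C$, and $f\sim g$ if $f\preceq g\preceq f$.

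Bell and Madill [BM] used the subwords of an iterated substitution to construct a graded nilpotent algebra of quadratic growth. Their algebra is not nil. Indeed, no finitely generated infinite-dimensional monomial algebra is nil, since the sum of its generators is not nilpotent. Behind their example lies the quantitative Kurosh problem: how can a finitely generated nil algebra grow?

### Previous results

- Golod [Go] constructed nil algebras of exponential growth over every field.
- Over **countable** fields, Lenagan and Smoktunowicz [LS] constructed an infinite-dimensional nil algebra of GK dimension at most 20. Lenagan, Smoktunowicz and Young [LSY] lowered the bound to 3. Quadratic growth was attained for Jacobson radical algebras over countable algebraically closed fields [SY].
- Over **uncountable** fields, Bell and Young [BY] obtained growth below any given superpolynomial function. Whether finite GK dimension is possible over such fields, and whether GK dimension two is possible over any field, was asked even for algebraic algebras [BSS, §6].
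- It was conjectured in [AAJZ] that every superlinear growth function of an algebra is the growth function of a nil algebra. Greenfeld and Zelmanov [GZ] realized each increasing submultiplicative $f$ between $f(n/\delta(n))$ and $p(n)f(n)$. Here $\delta\to\infty$ arbitrarily slowly, and $p$ is polynomial for countable fields and slightly superpolynomial in general.
- Smoktunowicz [S1] constructed a simple nil algebra over every countable field and asked about uncountable fields [S2]. The recent simplification [Gu] also requires countability.

### New results

**Theorem A.** *Let $F:\mathbb N\to\mathbb N$ be nondecreasing, with $F(n)\ge n^2$ and $F(2n)\le F(n)^2$ for all $n\ge1$. Suppose that*

*(I) $F(n)/n^2$ is unbounded, or (II) $K$ is countable.*

*Then there is a graded nil $K$-algebra, generated by two elements of degree one, whose growth function is equivalent to $F$.*

**Corollary 1.1.**

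1. *Over a countable field, the growth classes of finitely generated infinite-dimensional nil algebras are exactly the growth classes of finitely generated algebras that are not $O(n)$. In particular, $n^2$ occurs.*
2. *The same classification holds over every field, with the possible exception of the class of $n^2$.*
3. *Over every field, the set of GK dimensions of finitely generated nil algebras is $\{0\}\cup[2,\infty]$.*

**Theorem B.** *Over every field there is a simple nil algebra.*

Part 1 of the corollary is the conjecture of [AAJZ], in the form stated in [GZ]. We do not decide whether exactly quadratic growth occurs over uncountable fields. The papers [BZ, Gr] use a finer equivalence, without the outer constant, under which there are further obstructions to being a growth function. We make no claim about that equivalence.

### Methods

For Theorem A we replace the words in a substitution by noncommutative polynomials. The span of their factors is the graded dual of an algebra. That algebra is nil if long factors vanish on matrices, which we arrange by inserting polynomial identities into the substitution. The cut ranks in §3 are those of Nisan [N]. The use of widely spaced letters to tune growth follows an idea in [BZ].

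For Theorem B we use the tree representations, rank argument and compression presented by Gubarev [Gu]. We change the amplification step so that every copy of the tree acts on its own tensor factor. One compression can then handle all matrices of a given size at once.

Section 6, which proves Theorem B, depends only on §2.

## 2. Testing nilpotence with matrices

Let $P$ be a free unital algebra on a finite alphabet, and let $P_+$ be its augmentation ideal. Let $\langle\,,\rangle$ be the bilinear form for which the words are orthonormal. The next lemma uses the standard linear representation of a rational series.

**Lemma 2.1.** *For each $g\in P_+$ there are $r\geq 1$ and a homomorphism $\theta:P\to M_r(K[t])$ such that*
$$\theta(f)_{11}=\sum_{N\ge0}t^N\langle g^N,f\rangle\qquad(f\in P).\tag{2.1}$$
*If $T:P\to A$ is an algebra homomorphism and $\big(\sum_z\theta(z)\otimes T(z)\big)^L=0$, where $z$ runs over the letters, then $T(g)^L=0$.*

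*Proof.* We may assume $g\neq0$. Index rows and columns by the words of length less than $\deg g$, with the empty word $\varnothing$ first. For a letter $z$ put
$$\theta(z)_{u,v}=[v=uz]+t\langle g,uz\rangle[v=\varnothing],$$
where a bracket is 1 if its condition holds and 0 otherwise. For a word $w$, the entry $\theta(w)_{11}$ is the sum of $t^N\prod_i\langle g,w_i\rangle$ over all factorizations $w=w_1\cdots w_N$ into nonempty words. This proves (2.1).

The $(1,1)$ entry of $(\sum_z\theta(z)\otimes T(z))^m$ is therefore $\sum_Nt^N\otimes T((g^N)_m)$, where the subscript denotes the component of degree $m$. Under the hypothesis, $T((g^L)_m)=0$ for all $m\ge L$. Since $g^L$ has no components of lower degree, $T(g)^L=0$. ∎

## 3. Factors of polynomials

In §§3–5, let $P=K\langle x,y\rangle$. A *form* is a nonzero homogeneous element. For words $u,v$ put
$$\partial_{u,v}f=\sum_w\langle f,uwv\rangle w.$$
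Let $f$ be a form of degree $N$, and let $I=\{p+1,\dots,p+\ell\}\subseteq\{1,\dots,N\}$ be an interval of positions, possibly empty. Define
$$f|_I=\operatorname{span}\{\partial_{u,v}f:\ |u|=p,\ |v|=N-p-\ell\},\qquad \operatorname{Fac}(f)=\sum_I f|_I.$$
If $f=f_1gf_2$ is a product of forms, we have two immediate rules.

- If $I$ lies within the positions of $g$, then $f|_I$ is the corresponding space for $g$.
- If $I$ contains all the positions of $g$, then $f|_I\subseteq PgP$.

For a graded subspace $B$, let $\operatorname{Fac}B$ be the sum of $\operatorname{Fac}(f)$ over the forms in $B$. It suffices to sum over a spanning set.

Call a nonzero graded subspace $D$ *factorial* if it is closed under all $\partial_{u,v}$. The nonzero spaces $\operatorname{Fac}B$ are factorial, and so are sums of factorial spaces. If $D$ is factorial, then $D^\perp\subseteq P_+$ is a homogeneous ideal, because $\langle ugv,f\rangle=\langle g,\partial_{u,v}f\rangle$. The growth function of $P_+/D^\perp$ is
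$$\gamma(D,n)=\sum_{\ell=0}^n\dim D_\ell.$$
In particular, $\gamma(D,\cdot)$ is submultiplicative.

**Lemma 3.1.** *Let $D$ be factorial. Suppose that every homomorphism $\theta:P\to M_r(K[t])$, for every $r$, kills $D_\ell$ for all sufficiently large $\ell$. Then $P_+/D^\perp$ is nil.*

*Proof.* Given $g\in P_+$, take $\theta$ from Lemma 2.1, and choose $L$ with $\theta(D_\ell)=0$ for $\ell\ge L$. By (2.1), $g^L$ is orthogonal to these components. It is orthogonal to the lower components for degree reasons. ∎

For a form $f$ of degree $N\ge1$ and $0\le p\le N$, let $\rho_p(f)$ be the rank of $f$ as a tensor in $P_p\otimes P_{N-p}$. We call it the rank at the *cut* $p$. Since $\rho_0=\rho_N=1$, we may define
$$e(f)=\sum_{p=0}^{N-1}\rho_p(f)^2=\sum_{p=1}^{N}\rho_p(f)^2.$$
The rank of $f_1gf_2$ at a cut in $g$, including either end of $g$, is the corresponding rank of $g$. Hence $e(fg)=e(f)+e(g)$. If $f$ is a linear combination of forms $f_1,\dots,f_\nu$ of degree $N$, subadditivity of rank and Cauchy–Schwarz give
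$$\rho_p(f)^2\le\nu\sum_i\rho_p(f_i)^2.\tag{3.1}$$

To span $f|_I$, it suffices to use $\rho_p(f)$ words $u$ and $\rho_{p+\ell}(f)$ words $v$. Thus
$$\dim f|_I\le\rho_p\rho_{p+\ell}\le\tfrac12(\rho_p^2+\rho_{p+\ell}^2).\tag{3.2}$$
Summing over $p$ gives
$$\dim\operatorname{Fac}(f)_\ell\le e(f),\qquad \gamma(\operatorname{Fac}(f),n)\le2n\,e(f)\quad(n\ge1).\tag{3.3}$$

For forms $X,W$ of positive degree, with $\deg X=a$, define the subalgebra
$$B[X,W](n)=K\langle X,WX^s\rangle,\qquad s=\lceil n/a\rceil.$$
These subalgebras decrease as $n$ increases.

**Lemma 3.2.** *In degrees at most $n$, we have $\operatorname{Fac}B[X,W](n)\subseteq\operatorname{Fac}(X^{s+1}WX^s)$.*

*Proof.* Take a product of the two generators and multiply it on the left by $X^s$. Each occurrence of $W$ now has at least $s$ copies of $X$ on each side. An interval of length at most $sa$ that meets an occurrence of $W$ lies in the surrounding $X^sWX^s$. An interval that meets none lies in at most $s+1$ consecutive copies of $X$. ∎

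A *thin pair of degree $a$* is a pair of linearly independent forms $X,Y$ of degree $a$ with $e(X),e(Y)<2a$. For example, $(x,y)$ is thin. Distinct words in $X,Y$ are linearly independent, being tensor products of independent vectors. For a thin pair, Lemma 3.2 and (3.3) give
$$\gamma(\operatorname{Fac}B[X,Y](n),n)\le8n(s+1)a\le8n(n+2a).\tag{3.4}$$

## 4. A descending chain of factorial spaces

Fix $F$ as in Theorem A, and fix one of the cases (I), (II) that holds. Put $F_0(n)=\min(F(n),n^3)$. This function is nondecreasing and at least $n^2$. In case (I), $F_0(n)/n^2$ is unbounded.

We divide the homomorphisms $P\to M_r(K[t])$, $r\ge1$, into sets $\mathcal H_1,\mathcal H_2,\dots$ as follows.

- In case (I), $\mathcal H_k$ consists of all homomorphisms to $M_k(K[t])$.
- In case (II), there are only countably many homomorphisms, and each $\mathcal H_k$ consists of one of them.

**Lemma 4.1.** *Let $(X,Y)$ be a thin pair of degree $a$, and let $k\ge1$. For arbitrarily large $m$ there is a form $W\in K\langle X,YX^m\rangle$ such that:*

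*(a) $WX\ne XW$;*

*(b) $\theta(W)=0$ for all $\theta\in\mathcal H_k$;*

*(c) $\gamma(\operatorname{Fac}B[X,W](n),n)\le40F_0(n)$ for all $n>ma$.*

*Proof.* Let $Q=\sum_{\mathbf i}q_{\mathbf i}t_0^{i_0}\cdots t_N^{i_N}$ be a nonzero homogeneous commutative polynomial over $K$, with $N\ge1$. Let $\delta$ be its degree and $\nu$ its number of monomials. Put
$$W=\sum_{\mathbf i}q_{\mathbf i}\,X^{i_0}(YX^m)X^{i_1}(YX^m)\cdots(YX^m)X^{i_N}.$$
The $\nu$ words in $X,Y$ occurring here are distinct. Comparing the shortest initial run of $X$'s in $WX$ and in $XW$ proves (a).

Write $\alpha=\theta(X)$. By multilinearity, $\theta(W)=0$ for every $m$ provided that
$$\sum_{\mathbf i}q_{\mathbf i}\,\alpha^{i_0}\otimes\cdots\otimes\alpha^{i_N}=0,\tag{4.1}$$
where tensor products are over $K[t]$. We choose $Q$ first and $m$ afterwards.

For (c), let $n>ma$, $s=\lceil n/a\rceil$ and $H=X^{s+1}WX^s$. Then $a\le n$ and $sa\le2n$. By Lemma 3.2, it suffices to bound $\gamma(\operatorname{Fac}(H),n)$.

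**Case (I).** Take $N=k$ and the Vandermonde determinant $Q=\det(t_i^j)_{0\le i,j\le k}$. The left side of (4.1) is an alternating multilinear function of $1,\alpha,\dots,\alpha^k$. It vanishes by the Cayley–Hamilton theorem.

For $m\ge\delta$ we have $\deg W\le3kma$. By (3.1),
$$e(W)\le2\nu^2\deg W\le\Lambda ma,\qquad\Lambda=6k\nu^2.$$
The constant $\Lambda$ does not depend on $m$. Since $F_0$ is nondecreasing and $F_0(n)/n^2$ is unbounded, there are arbitrarily large $m$ with $F_0(ma)\ge(\Lambda ma)^2$. For such $m$, we have $e(H)\le10n+\Lambda ma$, so (3.3) gives
$$\gamma(\operatorname{Fac}(H),n)\le20n^2+2n\Lambda ma\le21n^2+(\Lambda ma)^2\le22F_0(n).$$

**Case (II).** Here $\alpha$ is a single $r\times r$ matrix, with entries of degree at most $b$, say. Take $N=2$. The $\binom{\delta+2}{2}$ tensors $\alpha^{i_0}\otimes\alpha^{i_1}\otimes\alpha^{i_2}$ with $i_0+i_1+i_2=\delta$ lie in a $K$-space of dimension $r^6(b\delta+1)$. For large $\delta$ they are dependent, which gives $Q$ satisfying (4.1).

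Take any $m\ge\nu^2(\delta+1)$. Divide the positions of $W$ into $2m+\delta+2$ blocks of length $a$. In each of its $\nu$ words, the first $Y$ lies in the zone $Z_1$ formed by blocks $1,\dots,\delta+1$. The second lies in the zone $Z_2$ formed by blocks $m+2,\dots,m+\delta+2$. The zones are disjoint. In $H$, all the words have the common prefix $X^{s+1}$ before $Z_1$ and the common suffix $X^{m+s}$ after $Z_2$.

Fix $1\le\ell\le n$, and consider the intervals $I$ of length $\ell$.

If $I$ misses one of the zones, then in each word it meets at most one $Y$, and it meets at most $s+1$ blocks. Hence $H|_I\subseteq\operatorname{Fac}(X^{s+1}YX^s)_\ell$. By (3.3), all these intervals together contribute dimension at most $4(s+1)a\le12n$.

If $I$ meets both zones, its first position lies in the prefix or in $Z_1$, and its last position lies in $Z_2$ or in the suffix. We sum (3.2) over these intervals. The squared ranks at cuts in the prefix and suffix total at most $2(s+1)a$ and $2(m+s)a$ respectively. By (3.1), each zone contributes at most $2\nu^2(\delta+1)a\le2ma$. These intervals therefore contribute dimension at most
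$$(2s+1+3m)a\le8n.$$

Thus $\dim\operatorname{Fac}(H)_\ell\le20n$, and $\gamma(\operatorname{Fac}(H),n)\le40n^2$. ∎

**Proposition 4.2.** *There are factorial spaces $T(2)\supseteq T(3)\supseteq\cdots$ with the following properties.*

1. *$\gamma(T(n),n)\le120F_0(n)$ for all $n\geq 2$.*
2. *For each $\theta:P\to M_r(K[t])$ there are $n,L$ such that $\theta(T(n)_\ell)=0$ for all $\ell\ge L$.*
3. *$\gamma(T(n),10qn)\ge n^q$ for all integers $n\ge2$ and $q\ge1$.*

*Proof.* We construct thin pairs $(X_k,Y_k)$ of degrees $a_k$, and integers $c_k$ with $c_k\le a_k\le3c_k$. Start with $(x,y)$ and $c_1=1$.

Given the $k$th pair, choose $m_k\ge2$ and $W_k$ by Lemma 4.1, and put $b_k=m_ka_k$. For a large integer $M>m_k$, set
$$X_{k+1}=W_kX_k^{M+1},\qquad Y_{k+1}=X_kW_kX_k^M,\qquad c_{k+1}=Ma_k.$$
The two forms are linearly independent, since their shortest initial runs of $X_k$'s differ. Both have $e$-value at most $e(W_k)+(M+1)(2a_k-1)$. For large $M$ they therefore form a thin pair, and $c_{k+1}\le a_{k+1}\le3c_{k+1}$.

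Define
$$B(n)=\begin{cases}B[X_k,Y_k](n),&c_k<n\le b_k,\\ B[X_k,W_k](n),&b_k<n\le c_{k+1}.\end{cases}$$
This chain is descending, because $X_k,W_k\in B(b_k)$ and $X_{k+1},Y_{k+1}\in B(c_{k+1})$. By (3.4) and Lemma 4.1(c),
$$\gamma(\operatorname{Fac}B(n),n)\le60F_0(n).$$

For $n>c_{k+1}$ we have $B(n)\subseteq K\langle X_{k+1},Y_{k+1}\rangle$. In a product of these two forms, every interval of length at least $2a_{k+1}$ contains a whole factor. Hence $\operatorname{Fac}B(n)$ lies in $PW_kP$ in those degrees, and is killed there by every $\theta\in\mathcal H_k$.

Now suppose $a_k^2<n\le b_k$. Then $s=\lceil n/a_k\rceil\ge\sqrt n$. The algebra $B(n)$ contains the $s+1$ independent forms
$$X_k^i(Y_kX_k^s)X_k^{s-i}\qquad(0\le i\le s),$$
of common degree at most $5n$. Their products of length $2q$ are independent, so
$$\gamma(\operatorname{Fac}B(n),10qn)\ge n^q\qquad(a_k^2<n\le b_k).\tag{4.2}$$

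To obtain this bound for every $n$, we run the construction twice, marking the second copy with primes. Each $b_k$ can be chosen arbitrarily large after $a_k$ is known. By performing the steps of the two copies alternately, we can arrange that
$$b_k'\ge a_{k+1}^2,\qquad b_{k+1}\ge(a_{k+1}')^2\qquad(k\ge1).$$
The intervals $(a_k^2,b_k]$ and $((a'_k)^2,b'_k]$ then cover all $n\ge2$. The spaces $T(n)=\operatorname{Fac}B(n)+\operatorname{Fac}B'(n)$ have all three properties. ∎

## 5. Prescribing the growth

**Proof of Theorem A.** The sequence $\eta_j=2^{-j}\log_2F(2^j)$ is nonincreasing. If its limit is positive, then $F\sim2^n$. In that case we use Golod's graded nil algebra on two generators, which exists over every field and has exponential growth [Go, E].

Assume now that $\eta_j\to0$. For large $j$, let $i(j)$ be the largest positive integer $i$ with $i/2^i\ge\eta_j$. Then $i(j)$ is nondecreasing and tends to infinity. Also $i(j)<j$, because $\eta_j\ge2j/2^j$. Put $n_j=2^{i(j)}$ and $q_j=2^j/n_j$. The definition of $i(j)$ gives
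$$n_j^{q_j/2}<F(2^j)\le n_j^{q_j}.\tag{5.1}$$

Choose $j_0$ with $n_{j_0}\ge120$. We claim that for $j\ge j_0$,
$$\gamma(T(n_j),10\cdot2^j)\ge F(2^j),\qquad\gamma(T(n_j),2^{j-3})\le120F(2^j).\tag{5.2}$$
The first inequality follows from (5.1) and Proposition 4.2(3). If $q_j\le8$, then $2^{j-3}\le n_j$, and the second follows from Proposition 4.2(1). Otherwise $q_j/8$ is an integer, and submultiplicativity gives
$$\gamma(T(n_j),2^{j-3})\le(120n_j^3)^{q_j/8}\le n_j^{q_j/2}<F(2^j).$$

By (5.2), $T(n_j)$ contains a factorial subspace $D^{(j)}$ of total dimension exactly $F(2^j)$, concentrated in degrees at most $10\cdot2^j$. To obtain it, take all components of $T(n_j)$ below a suitable degree, together with a subspace of the component in that degree.

Starting from $j_0$, let $j_{u+1}$ be the least $j$ with $F(2^j)\ge2F(2^{j_u})$. Put
$$D=\sum_{u\ge0}D^{(j_u)}.$$
If $j_u\le j<j_{u+1}$, then
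$$\gamma(D,10\cdot2^j)\ge F(2^{j_u})>\tfrac12F(2^j).$$
Since the spaces $T(n_j)$ descend, we also have
$$D\subseteq T(n_j)+\sum_{j_u<j}D^{(j_u)}.\tag{5.3}$$
The finite sum has dimension at most $2F(2^j)$, because its terms at least double in dimension. Hence $\gamma(D,2^{j-3})\le122F(2^j)$. These two bounds and monotonicity give $\gamma(D,\cdot)\sim F$.

By (5.3), $D_\ell\subseteq T(n_j)_\ell$ for $\ell>10\cdot2^j$. Since $n_j\to\infty$, Proposition 4.2(2) and Lemma 3.1 show that $P_+/D^\perp$ is nil. ∎

**Proof of Corollary 1.1.** Let $g$ be the growth function of a finitely generated algebra, and suppose $g$ is not $O(n)$. Bergman's gap theorem gives $g(n)-g(n-1)\ge n+1$ for all $n\geq 1$; see [KL, Theorem 2.5 and its proof]. Since $g$ is submultiplicative, $F=2g$ satisfies the inequalities in Theorem A. It satisfies (I) unless $g\sim n^2$.

Conversely, a finitely generated algebra of at most linear growth satisfies a polynomial identity [SSW]. A finitely generated nil PI algebra is finite-dimensional, by the theorem of Kaplansky and Levitzki. This proves parts 1 and 2, and excludes GK dimensions in $(0,2)$.

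For part 3, take $F(n)=8n^2\lceil\log_2(2n)\rceil$ for dimension 2, and $F(n)=\lceil2^{\alpha+1}n^\alpha\rceil$ for dimension $\alpha>2$. Golod's algebra has infinite GK dimension, and finite-dimensional nilpotent algebras have GK dimension 0. ∎

## 6. Simple nil algebras

We reset the notation of §§3–5. Put
$$P=K\langle a,c_1,\dots,c_5,d_1,\dots,d_5\rangle,\qquad\omega=a-\sum_{i=1}^5c_ia^2d_i.$$
We shall find a nil image of $P_+$ in which $\omega=0$ and $a\ne0$. **In this section linear maps are composed from left to right.** Subsections 6.1, 6.2 and 6.4 adapt [Gu]. The new step is in §6.3.

### 6.1. Tree representations

The *vertices* of the tree of height $h\ge1$ are the binary words $v$ with $|v|\le h$. The *leaves* are those of length $h$. Each vertex has two *points* $v^-$ and $v^+$, of *level* $|v|$. We identify $(v0)^+$ with $(v1)^-$. The directed edges are:

- an $a$-edge $v^-\to v^+$ for every vertex $v$;
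- a $c$-edge $v^-\to(v0)^-$ and a $d$-edge $(v1)^+\to v^+$ for every $v$ that is not a leaf.

Order the points recursively: first $v^-$, then the points of the subtree at $v0$, then those of the subtree at $v1$, and finally $v^+$. Every edge goes forward and changes the level by at most one.

The points strictly between $v^-$ and $v^+$ are said to be *inside* $v$. The only edge entering this set starts at $v^-$, and the only edge leaving it ends at $v^+$.

A *system* $G$ of height $h$ consists of nonzero finite-dimensional spaces $E_v$ and, for $|v|<h$, linear maps
$$C_{v,i}:E_v\to E_{v0},\qquad D_{v,i}:E_{v1}\to E_v\qquad(1\le i\le5).$$
We require that $E_{v0}=E_{v1}$, that all leaf spaces have the same dimension, and that
$$\sum_iC_{v,i}D_{v,i}=\mathrm{id}_{E_v}.$$
Its *ratio* is $\Delta(G)=\dim E_\varnothing/\dim E_{\rm leaf}$.

Attach $E_v$ to the points $v^\pm$, and let $V_G$ be the direct sum of the spaces over all points. Define $T_G:P\to\operatorname{End}(V_G)$ as follows. The letter $a$ acts by identity maps along the $a$-edges, $c_i$ acts by the maps $C_{v,i}$ along the $c$-edges, and $d_i$ acts by the maps $D_{v,i}$ along the $d$-edges.

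The paths of type $caad$ are exactly
$$v^-\to(v0)^-\to(v1)^-\to(v1)^+\to v^+.$$
Thus $T_G(\omega)$ consists only of the identity maps along the $a$-edges of the leaves. It has rank $2^h\dim E_{\rm leaf}>0$. Since $T_G(a)$ has rank at least $\dim E_\varnothing$,
$$\frac{\operatorname{rank}T_G(a)}{\operatorname{rank}T_G(\omega)}\ge\frac{\Delta(G)}{2^h}.\tag{6.1}$$

### 6.2. Opaque systems

Let $\theta:P\to M_r(R)$ be a homomorphism, where $R$ is any commutative $K$-algebra. Give the three edges belonging to $v$ the weights
$$\theta(a)\otimes\mathrm{id},\qquad\sum_i\theta(c_i)\otimes C_{v,i},\qquad\sum_i\theta(d_i)\otimes D_{v,i}.$$
We regard these as $r\times r$ matrices whose entries are $R$-linear maps between the spaces $R\otimes E_v$. The weight of a path is the ordered product of its edge weights.

Put $\Theta=\sum_z\theta(z)\otimes T_G(z)$, summed over the letters. The $(p,p')$ block of $\Theta^m$ is the total weight of the paths of length $m$ from $p$ to $p'$.

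For a leaf $w$, define:

- $\varphi_w$, the total weight of the paths from $\varnothing^-$ to $w^-$ in which only the last point has level $h$;
- $\psi_w$, the total weight of the paths from $w^+$ to $\varnothing^+$ in which only the first point has level $h$.

Call $G$ *$r$-opaque* if all $\varphi_w$ and $\psi_w$ vanish, for every $R$ and every $\theta:P\to M_r(R)$.

Call $G$ *$(r,k)$-good* if $k$ divides $h$ and the subsystem on the vertices $vw$, $|w|\le k$, is $r$-opaque whenever $k$ divides $|v|$ and $|v|<h$. In particular, an $r$-opaque system of height $h$ is $(r,h)$-good.

**Lemma 6.1.** *If $G$ is $(r,k)$-good and $L=2^{2k+1}$, then $\Theta^L=0$ for every $\theta:P\to M_r(R)$.*

*Proof.* A *grid point* is a point whose level is divisible by $k$. Fix two grid points of different levels, and consider the paths from one to the other with no intermediate grid point. If there are any, they are exactly the paths defining some $\varphi_w$ or $\psi_w$ in one of the opaque subsystems. Their total weight is zero.

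Now fix points $p,p'$, and group the paths from $p$ to $p'$ by the sequence of grid points that they visit. The total weight of a group is a product, with a factor for each consecutive pair of grid points. It therefore vanishes unless all grid points in the sequence have the same level.

On each remaining path, including those with no grid point, the levels lie in an interval $(\ell-k,\ell+k)$ with $k\mid\ell$. If $\ell\ge k$, the path stays inside one vertex of level $\ell-k$, at relative depth less than $2k$. If $\ell=0$, it stays at levels less than $k$. In either case fewer than $L$ points are available, so the path has fewer than $L$ edges.

Apply this argument to the homomorphism $z\mapsto\xi\theta(z)$ over $R[\xi]$, where $\xi$ is an indeterminate. It shows that $\sum_m\xi^m\Theta^m$ has degree less than $L$ in $\xi$. Hence $\Theta^L=0$. ∎

### 6.3. Handling all matrices of one size

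**Lemma 6.2.** *Let $\dim E=n$ and $s,N\ge1$. There are subspaces $U,U'\subseteq E^{\otimes N}$ with*
$$\operatorname{codim}U,\ \dim U'\le s^N(N+1)^{sn}$$
*such that the following hold for every commutative $K$-algebra $R$.*

1. *For any $\lambda_1,\dots,\lambda_s\in R\otimes E^*$, all products $\lambda_{i_1}\otimes\cdots\otimes\lambda_{i_N}$ vanish on $U$.*
2. *For any $v_1,\dots,v_s\in R\otimes E$, all products $v_{i_1}\otimes\cdots\otimes v_{i_N}$ lie in $R\otimes U'$.*

*Proof.* Take the $sn$ coordinates of the $\lambda_i$ to be commuting indeterminates. Each of the $s^N$ products is a polynomial of degree $N$ with coefficients in $(E^*)^{\otimes N}$. It has at most $(N+1)^{sn}$ coefficients. Let $U$ be the common kernel of all these coefficients. Assertion 1 follows by specialization. For assertion 2, let $U'$ be the span of the corresponding coefficients for generic $v_i$. ∎

**Proposition 6.3.** *Let $G$ have height $h$ and ratio $\Delta>r^24^h$. Then there is an $r$-opaque system $G'$, of height $h'$ divisible by $h$, with $\Delta(G')>(r+1)^24^{h'}$. Moreover, $G'$ is $(r',k)$-good whenever $G$ is.*

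*Proof.* **Step 1: stack independent copies of $G$.** Let $N$ be large. In the tree of height $Nh$, let $I$ be the set of vertices of levels $0,h,\dots,(N-1)h$.

For $u\in I$ and a vertex $v$, define a vertex $v[u]$ of $G$ as follows. If $u$ is not a prefix of $v$, put $v[u]=\varnothing$. If $v=uv'$, let $v[u]$ consist of the first $\min(h,|v'|)$ letters of $v'$. Put
$$\widehat E_v=\bigotimes_{u\in I}E_{v[u]}.$$
Siblings have equal spaces.

Every vertex that is not a leaf can be written uniquely as $v=uv'$, with $u\in I$ and $|v'|<h$. Its space and that of its children differ only in the factor indexed by $u$. Let $\widehat C_{v,i}$ and $\widehat D_{v,i}$ act as $C_{v',i}$ and $D_{v',i}$ on that factor, and as the identity on all others.

This defines a system $\widehat G$ of ratio $\Delta^N$, with root space $\widehat E=E_\varnothing^{\otimes I}$. If $k\mid h$, each subsystem of height $k$ starting at a level divisible by $k$ is a corresponding subsystem of $G$, tensored with a fixed space. So $\widehat G$ is $(r',k)$-good whenever $G$ is.

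The essential feature of the construction is:

$(*)$ *The factor indexed by $u$ is acted on only by edges lying between $u^-$ and $u^+$.*

**Step 2: factor the weights.** Put $n=\dim E_\varnothing$ and
$$s=r^22^h\dim E_{\rm leaf}=r^22^hn/\Delta,$$
where $E_{\rm leaf}$ refers to $G$. Take $U,U'$ from Lemma 6.2, with $E=E_\varnothing$.

Fix a leaf $w$ of $\widehat G$. Let $u_0,\dots,u_{N-1}$ be its prefixes in $I$, with $|u_j|=jh$. Let $U_w\subseteq\widehat E$ be the tensor product of $U$, placed in these $N$ factors, with all the remaining factors. Define $U'_w$ in the same way.

We claim that, for every $\theta:P\to M_r(R)$,
$$\text{every entry of }\widehat\varphi_w\text{ kills }U_w,\qquad
\text{every entry of }\widehat\psi_w\text{ has image in }R\otimes U'_w.\tag{6.2}$$

A path contributing to $\widehat\varphi_w$ passes through each $u_j^-$ and then remains inside $u_j$. Let $\sigma_j$ be its segment from $u_j^-$ to the first subsequent point of level $(j+1)h$. This point is reached by a $c$-edge, so it is $(u_jw_j)^-$ for a leaf $w_j$ of $G$. The path decomposes uniquely as
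$$\sigma_0\tau_0\sigma_1\tau_1\cdots\tau_{N-2}\sigma_{N-1},$$
where the connecting paths $\tau_j$ may be empty.

Fix the $w_j$ and the $\tau_j$. Then the $\sigma_j$ range independently over the paths defining $\varphi_{w_j}$ in the copy of $G$ at $u_j$. Sum over them and expand the products of $r\times r$ matrices. Each entry of $\widehat\varphi_w$ becomes a sum of maps
$$f_0t_0f_1t_1\cdots t_{N-2}f_{N-1}.$$
Here $f_j$ is an entry of $\varphi_{w_j}$ acting on the factor $u_j$, and $t_j$ is an entry of the weight of $\tau_j$.

By $(*)$, all maps preceding $f_j$ act as the identity on the factor $u_j$. Each such product therefore equals
$$f_0\otimes\cdots\otimes f_{N-1}\otimes\mathrm{id}$$
followed by an $R$-linear map. Choose bases of the leaf spaces of $G$. The coordinates of all entries of all the matrices $\varphi_v$ of $G$ form a list of $s$ elements of $R\otimes E_\varnothing^*$. By Lemma 6.2(1), the displayed map kills $U_w$.

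For $\widehat\psi_w$, take $\sigma_j$ to be the segment ending at $u_j^+$ and starting at the last preceding point of level $(j+1)h$. Summing over this segment gives some $\psi_{w_j}$ acting on the factor $u_j$. By $(*)$, nothing acts on that factor afterwards. Each entry of $\widehat\psi_w$ is therefore a sum of maps that end with $f_0\otimes\cdots\otimes f_{N-1}\otimes\mathrm{id}$, where $f_j$ is an entry of $\psi_{w_j}$. The images of the basis vectors under all entries of all the $\psi_v$ form a list of $s$ elements of $R\otimes E_\varnothing$. Lemma 6.2(2) completes the proof of (6.2).

**Step 3: compress the root.** Put $H=\bigcap_wU_w$ and $S=\sum_wU'_w$, over the $2^{Nh}$ leaves. These spaces do not depend on $\theta$. Both $\operatorname{codim}H$ and $\dim S$ are at most $\varepsilon_N\dim\widehat E$, where
$$\varepsilon_N=2^{Nh}\Big(\frac sn\Big)^N(N+1)^{sn}=\Big(\frac{r^24^h}{\Delta}\Big)^N(N+1)^{sn}.$$
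Since $s$ and $n$ do not depend on $N$, we have $\varepsilon_N\to0$. Choose $N$ so large that
$$\varepsilon_N\le\tfrac14,\qquad \tfrac12\Delta^N>(r+1)^24^{Nh}.$$

Let $W$ be a complement of $H\cap S$ in $H$. Then $\dim W\ge\frac12\dim\widehat E$ and $W\cap S=0$. Let $\iota:W\to\widehat E$ be the inclusion, and let $\pi:\widehat E\to W$ be a projection that kills $S$.

Obtain $G'$ from $\widehat G$ by replacing the root space with $W$, and the root maps with $\iota\widehat C_{\varnothing,i}$ and $\widehat D_{\varnothing,i}\pi$. Since $\iota\pi=\mathrm{id}_W$, this is a system. Its ratio is at least $\Delta^N/2$.

In every subsystem starting at the root, the maps $\varphi$ and $\psi$ are replaced by $\iota\varphi$ and $\psi\pi$. All other subsystems are unchanged. Goodness is therefore preserved. Finally, $G'$ is $r$-opaque by (6.2). ∎

### 6.4. Proof of Theorem B

Let $G_1$ have height 1, root space $K^5$ and leaf spaces $K$. Let its maps be the coordinate projections and inclusions. Its ratio is $5>4$.

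Applying Proposition 6.3 for $r=1,2,\dots$ gives systems $G_j$ of heights $h_j$ such that
$$\Delta(G_j)>j^24^{h_j},\qquad G_j\text{ is }(r,h_{r+1})\text{-good for every }r<j.$$
Write $T_j=T_{G_j}$. In the product $\Pi=\prod_j\operatorname{End}(V_{G_j})$, consider the ideal
$$J=\Big\{(M_j):\ \sup_j\frac{\operatorname{rank}M_j}{\operatorname{rank}T_j(\omega)}<\infty\Big\}.$$
It contains $(T_j(\omega))_j$ and every finitely supported sequence. By (6.1), it does not contain $(T_j(a))_j$.

Let $A$ be the image of $P_+$ in $\Pi/J$. Given $g\in P_+$, take $\theta$ and $r$ from Lemma 2.1. By Lemmas 6.1 and 2.1, there is an $L$, independent of $j$, such that $T_j(g)^L=0$ for all $j>r$. Thus $A$ is nil. In $A$ we have
$$0\ne a=\sum_i(c_ia)(ad_i).\tag{6.3}$$

We finish with Ryabukhin's argument, as recalled in [Gu, Proposition 2.1]. Factor out an ideal of $A$ that is maximal among those not containing $a$. In the quotient $\bar A$, the ideal $M$ generated by $a$ is the smallest nonzero ideal. By (6.3), $M^2=M$.

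Let $Q$ be a nonzero ideal of the ring $M$, and let $\bar A^1$ be the unital hull of the algebra $\bar A$. Then $\bar A^1Q\bar A^1=M$, so
$$M=M^3=M\bar A^1Q\bar A^1M\subseteq MQM\subseteq Q.$$
Hence $M$ is a simple nil $K$-algebra. ∎
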